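\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{definition}\newtheorem{Def}{Definition}
\theoremstyle{plain}\newtheorem{Th}{Theorem}
\theoremstyle{remark}\newtheorem{Rem}{Fact}
\theoremstyle{plain}\newtheorem{Le}{Lemma}
\theoremstyle{plain}\newtheorem{Cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}

\title{Littlewood--Paley--Rubio de Francia inequality for polyhedra: the admissible sets of directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The one-sided Littlewood--Paley inequality is known for disjoint intervals (Rubio de Francia) and for disjoint boxes parallel to the axes (Journ\'e). We determine, in every dimension, all sets of directions that may replace the axes. The inequality holds for disjoint parallelepipeds with face normals in $\Omega$, for one $p>2$, if and only if $\Omega$ is lacunary of finite order. It then holds for all $2\le p<\infty$ and for disjoint convex polyhedra with a bounded number of faces and normals in $\Omega$. In the course of the proof we show that every set of directions with a bounded maximal operator is lacunary of finite order.
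\end{abstract}

\section{History}
For a measurable set $K\subset\R^n$, put $S_Kf=(\widehat f\chi_K)^\vee$. We study the inequality
\begin{equation}\label{RF}
\Big\|\Big(\sum_\mu|S_{K_\mu}f|^2\Big)^{1/2}\Big\|_p\le C\|f\|_p,\qquad f\in L^2\cap L^p,
\end{equation}
in which the sets $K_\mu$ are pairwise disjoint and belong to a given class, and $C$ does not depend on their choice. Rubio de Francia~\cite{Ru} obtained~\eqref{RF} for intervals and $2\le p<\infty$. Journ\'e~\cite{Jo} did the same for boxes in $\R^n$ with edges parallel to the axes. A dual form of~\eqref{RF} reads
\begin{equation}\label{Dual}
\Big\|\sum_\mu f_\mu\Big\|_p\le C\Big\|\Big(\sum_\mu|f_\mu|^2\Big)^{1/2}\Big\|_p,\qquad \supp\widehat f_\mu\subset K_\mu,
\end{equation}
with $1<p\le2$. For intervals, it was extended to $p=1$ by Bourgain~\cite{Bo} and to $p<1$ by Kislyakov and Parilov~\cite{KiPa}. Osipov proved~\eqref{Dual} for boxes and $0<p\le 2$ in~\cite{Os1}, and found versions of~\eqref{RF} for $\mathrm{BMO}$ and H\"older classes on the line in~\cite{Os2}.

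In all these results the directions of the faces are fixed. Some restriction is unavoidable: Fefferman's construction~\cite{Fe} rules out balls, and also rectangles of arbitrary orientation. For sectors and rectangles with $N$ directions in the plane, there are estimates whose constants grow with $N$, see~\cite{Co,ADHPR}. Thus it remains to find out for which infinite sets of directions the theorem of Rubio de Francia and Journ\'e is true.

The corresponding question for directional maximal operators has a long history, and its link with Fourier multipliers goes back to C\'ordoba and R.~Fefferman~\cite{CoFe}. Boundedness was proved for increasingly general lacunary sets in~\cite{NSW,SjSj,Ca} and finally by Parcet and Rogers~\cite{PR1,PR2}. The converse in the plane is due to Bateman~\cite{Ba}. Below we show that lacunarity is exactly the condition for~\eqref{RF}.

\section{Preliminaries}
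Throughout, $\Omega$ and $A$ are sets of nonzero vectors in $\R^n$, and $A$ is finite. Only the directions of these vectors matter. An \emph{$(\Omega,k)$-polyhedron} is an intersection of $k$ half-spaces $\{\xi\colon\langle v,\xi\rangle>c\}$, not necessarily distinct, where each $v$ is parallel to an element of $\Omega$. It may be unbounded.

\paragraph{Lacunary sets.}
We use an affine invariant form of the definition in~\cite{PR2}.

\begin{Def}\label{DefOrder}
A set $A$ has \emph{order $0$} if it contains at most one direction. It has \emph{order at most $L+1$} in each of the following two cases.
\begin{enumerate}
\item[1)] $A$ is a union of two sets of order at most $L$.
\item[2)] There is a subspace $V\supset A$ and a basis $\omega_1,\dots,\omega_m$ of $V^*$ such that no $\omega_a$ vanishes at a point of $A$ and all the sets
\begin{equation}\label{Pieces}
A_{a,b,j}=\big\{v\in A\colon 2^j\le|\omega_a(v)/\omega_b(v)|<2^{j+1}\big\},\quad b<a,\ j\in\Z,
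\end{equation}
have order at most $L$.
\end{enumerate}
We call $\Omega$ \emph{lacunary of finite order} if the orders of its finite subsets are bounded.
\end{Def}

The order does not increase when we pass to a subset. A union of $N$ sets of order at most $L$ has order at most $L+N$.

\paragraph{Rank.}
The next notion measures how deep a Cantor-type configuration can be found in $A$.

\begin{Def}
Let $0<\varepsilon\le1/4$, and let $\omega$ be a linear functional that does not vanish on $A$. Two subsets $B_0,B_1\subset A$ are \emph{separated} if there is a linear functional $\ell$ such that
$$
|\ell(v)/\omega(v)-i|\le\varepsilon\quad\text{for } v\in B_i,\quad i=0,1.
$$
The \emph{rank} $\rk_\varepsilon(A,\omega)$ is $-1$ if $A$ is empty, and is at least $0$ otherwise. It is at least $s+1\ge1$ if and only if $A$ has two separated subsets of rank at least $s$. We say that $\Omega$ has \emph{finite rank} if, for some $\varepsilon$, the numbers $\rk_\varepsilon(A,\omega)$ are bounded uniformly in $A\subset\Omega$ and $\omega$.
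\end{Def}

Note that $\omega$ stays the same during the recursion, whereas $\ell$ may change at every step.

\paragraph{Known results.}
We put
$$
M_Af(x)=\max_{v\in A}\ \sup_{t>0}\frac1{2t}\int_{-t}^t|f(x+\tau v)|\,d\tau,
$$
and say that $M_\Omega$ is bounded on $L^q$ if the operators $M_A$, $A\subset\Omega$, are uniformly bounded there. Apart from textbook facts, we rely on three results.

\begin{Le}[Parcet and Rogers~\cite{PR2}]\label{LePR}
If $A$ has order at most $L$ and $1<q<\infty$, then $\|M_A\|_{L^q\to L^q}\le C(n,q,L)$.
\end{Le}

More precisely, it is proved in~\cite{PR2} that $\|M_A\|\le C(n,q)\sup\|M_{A_{a,b,j}}\|$ when the $\omega_a$ are the coordinates in $\R^n$. Lemma~\ref{LePR} follows by linear changes of variables, Fubini's theorem, and induction on $L$.

\begin{Le}[Bourgain~\cite{Bo} for $m=1$, Osipov~\cite{Os1}]\label{LeOs}
Inequality~\eqref{Dual} holds with $p=1$ and $C=C(m)$ for pairwise disjoint boxes in $\R^m$ with edges parallel to the axes.
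\end{Le}

\begin{Le}[weighted Littlewood--Paley inequality, see~\cite{Ku}]\label{LeKu}
Let $\lambda>1$ and $\theta\in C_c^\infty(0,\infty)$, and let $\Theta_j$ be the operator on $\R$ with multiplier $\theta(\lambda^{-j}\xi)$. For every Muckenhoupt $A_1$ weight $W$,
$$
\int\Big|\sum_{j\in\Z}\Theta_jg_j\Big|^2W\le C\sum_{j\in\Z}\int|g_j|^2W,
$$
where $C$ depends only on $\lambda$, $\theta$, and the $A_1$ constant of $W$.
\end{Le}

\section{Main result and its discussion}

\begin{Th}\label{Main}
Suppose that $\Omega$ spans $\R^n$. The following statements are equivalent.
\begin{enumerate}
\item[\textup{(a)}] For every $k$ and every $p\in[2,\infty)$, inequality~\eqref{RF} holds for pairwise disjoint $(\Omega,k)$-polyhedra.
\item[\textup{(b)}] For some $p\in(2,\infty)$, inequality~\eqref{RF} holds for pairwise disjoint parallelepipeds with face normals in $\Omega$.
\item[\textup{(c)}] $M_\Omega$ is bounded on $L^q$ for some $q\in(1,\infty)$.
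\item[\textup{(d)}] $\Omega$ has finite rank.
\item[\textup{(e)}] $\Omega$ is lacunary of finite order.
\end{enumerate}
The constant in~\textup{(a)} depends only on $n$, $k$, $p$, and the order of $\Omega$.
\end{Th}

By duality we obtain the following.

\begin{Cor}
If $\Omega$ is lacunary of finite order, then~\eqref{Dual} holds for pairwise disjoint $(\Omega,k)$-polyhedra and $1<p\le2$.
\end{Cor}

For instance, take Carbery's set $\{(2^{j_1},\dots,2^{j_n})\colon j_a\in\Z\}$. Each of its pieces~\eqref{Pieces} is a linear image of the same set in dimension $n-1$, so its order is at most $n-1$. Hence~\eqref{RF} holds for any disjoint simplices whose faces have such normals, whatever their sizes and positions. On the other hand, the set of vectors $(t,1)$ with $t$ in the ternary Cantor set has infinite rank. For it, statement~(b) fails for every $p>2$.

We make no claim about polyhedra with an unbounded number of faces, or about~\eqref{Dual} for $p\le1$.

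\paragraph{Comparison with earlier work.}
The implication (e)$\Rightarrow$(c) is Lemma~\ref{LePR}, and the planar case of (c)$\Rightarrow$(e) is the subject of~\cite{Ba}. Parcet and Rogers conjectured in~\cite{PR1} that their bounds cover the largest possible class of directions. The implication (c)$\Rightarrow$(e) confirms this, with the proviso that our bases need not be orthonormal. In~\cite{PR2} they also related~(c) to the two-dimensional shadows of $\Omega$, and Kakeya-type sets in higher dimensions were constructed in~\cite{KrPr}. We do not use those results, because our proof of~(a) needs lacunarity itself. As far as we know, the implication (e)$\Rightarrow$(a) is new even for the directions $(1,2^{-j})$ in the plane.

Two ideas in the proof are borrowed. The decomposition into wedges in Lemma~\ref{LeLoc} and the absorption that follows it come from the theory of lacunary maximal operators~\cite{NSW,Ca,PR2}. We apply them to the squares of the frequency pieces of $f$, whose spectra are centered at the origin. The use of percolation on a tree to produce Kakeya-type sets is due to Bateman and Katz~\cite{BaKa,Ba}.

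\paragraph{Concerning weights.}
One might hope to deduce~(a) from~(c) by proving~\eqref{RF} in $L^2(W)$ for weights $W$ that are $A_1$ along the directions of $\Omega$. Such an inequality is false already for $n=1$, see~\cite{ShSh,Kr}. We use these weights only to pass from sharp cut-offs to smooth ones.

\medskip
The implication (a)$\Rightarrow$(b) is trivial. Sections~\ref{SecDec} and~\ref{SecRem} contain the proof of (e)$\Rightarrow$(a), except for two lemmas that are proved in Section~\ref{SecBox}. The chain (b)$\Rightarrow$(c)$\Rightarrow$(d)$\Rightarrow$(e) is in Section~\ref{SecConc}.

\section{Decomposition of polyhedra}\label{SecDec}
For $p=2$, inequality~\eqref{RF} is the Plancherel theorem. So we put $p=2r$, where $1<r<\infty$. By density, we may assume that $f$ is a Schwartz function with compact spectrum.

Fix $\psi\in C_c^\infty(-2,2)$ such that $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. By a \emph{cell} $\Delta$ we mean a finite list of pairs $(v_i,c_i)$ with $v_i\in\R^n\setminus\{0\}$ and $c_i\in\R$. Here the lengths of the vectors do matter. For $\gamma>0$ we put
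$$
\gamma\Delta=\bigcap_i\{\xi\colon|\langle v_i,\xi\rangle-c_i|<\gamma\},\qquad
\widehat{f_\Delta}(\xi)=\widehat f(\xi)\prod_i\psi(\langle v_i,\xi\rangle-c_i).
$$
A \emph{family} $\F$ is a finite indexed collection of cells, all with the same number of pairs, such that the sets $3\Delta$ are pairwise disjoint. We write
$$
H_\F=\sum_{\Delta\in\F}|f_\Delta|^2 .
$$
Let $A_i(\F)$ be the set of the $i$th vectors of the cells in $\F$. We say that $\F$ is of \emph{class $(k,L)$} if its cells have at most $k$ pairs and the orders of the sets $A_i(\F)$ add up to at most $L$. Finitely many families $\F_\alpha$ form a \emph{system} if the sets $3\Delta$ are pairwise disjoint over all cells of all these families.

\begin{Th}\label{Diag}
For every system of families $\F_\alpha$ of class $(k,L)$,
$$
\sum_\alpha\|H_{\F_\alpha}\|_r^r\le C(n,k,L,r)\,\|f\|_{2r}^{2r}.
$$
\end{Th}

The directions in different families are allowed to be unrelated. We need the theorem for a single family only, but the general form is what makes induction possible. It is proved in the next section.

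\paragraph{Proof of (e)$\Rightarrow$(a).}
It suffices to treat finitely many polyhedra
$$
K_\mu=\bigcap_{i=1}^k\{\xi\colon\langle v_{\mu,i},\xi\rangle>c_{\mu,i}\}.
$$
Let $A$ be the set of all $v_{\mu,i}$, and let $L$ be the order of $\Omega$. Put $\lambda=1.05$. For $j\in\Z^k$, let $\Delta(\mu,j)$ be the cell formed by the pairs
$$
\big(10\lambda^{-j_i}v_{\mu,i},\ 10\lambda^{-j_i}c_{\mu,i}+10\big),\qquad i=1,\dots,k.
$$
The set $3\Delta(\mu,j)$ is given by the conditions
$$
0.7\,\lambda^{j_i}<\langle v_{\mu,i},\xi\rangle-c_{\mu,i}<1.3\,\lambda^{j_i},
$$
so it lies in $K_\mu$. These sets are pairwise disjoint when $j$ runs over one residue class modulo $20$. Each finite collection of such cells is a family of class $(k,kL)$, and Theorem~\ref{Diag} yields
\begin{equation}\label{Smooth}
\Big\|\sum_{\mu,j}|f_{\Delta(\mu,j)}|^2\Big\|_r\le C\|f\|_{p}^2 .
\end{equation}

Let $w\ge0$ and $\|w\|_{r'}=1$. By Lemma~\ref{LePR}, the norm $N$ of $M_A$ on $L^{r'}$ is at most $C(n,r,L)$. The function $W=\sum_{l\ge0}(2N)^{-l}M_A^lw$ satisfies
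$$
W\ge w,\qquad\|W\|_{r'}\le2,\qquad M_AW\le2NW.
$$
Thus $W$ is an $A_1$ weight, uniformly on almost all lines parallel to vectors of $A$.

Choose $\theta\in C_c^\infty(0.9,1.1)$ with $\sum_j\theta(\lambda^{-j}t)=1$ for $t>0$. Then $\theta(t)=\theta(t)\psi(10t-10)$. We apply Lemma~\ref{LeKu}, after a modulation, along $v_{\mu,1},\dots,v_{\mu,k}$ in turn and obtain
$$
\int|S_{K_\mu}f|^2W\le C\sum_j\int|f_{\Delta(\mu,j)}|^2W .
$$
Summing over $\mu$ and using~\eqref{Smooth}, we get $\int\sum_\mu|S_{K_\mu}f|^2w\le C\|f\|_p^2$. This is~\eqref{RF}.

\section{Removal of one direction}\label{SecRem}
For a tuple $u=(u_1,\dots,u_m)$ of linearly independent vectors and $\tau\in\R^m$, write $\tau\cdot u=\sum\tau_au_a$. We introduce the averages
$$
E_uh(x)=\int_{\R^m}h(x-\tau\cdot u)\,\rho(\tau)\,d\tau,\qquad\rho(\tau)=\prod_a(1+\tau_a^2)^{-1}.
$$
These operators are symmetric, and $E_uE_uh\le CE_uh$ for $h\ge0$. We say that $u$ is \emph{parallel} to $e=(e_1,\dots,e_m)$ if each $u_a$ is a nonzero multiple of $e_a$.

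\begin{Rem}\label{FactKernel}
Let $T$ have multiplier $\Phi(\langle u_1,\xi\rangle,\dots,\langle u_m,\xi\rangle)$, where $\Phi$ is smooth and supported in a cube. Then $|Th|\le CE_u|h|$ and $|Th|^2\le CE_u|h|^2$. The same is true with $\rho$ replaced by any fixed power $\rho^N$, $N\ge1$. The constants depend on $\Phi$ only through the size of the cube and bounds for the derivatives.
\end{Rem}
\begin{proof}
We have $Th(x)=\int h(x-\tau\cdot u)\Phi^\vee(\tau)\,d\tau$ and $|\Phi^\vee|\le C\rho^N$.
\end{proof}

\begin{Rem}\label{FactMax}
Let $M_e$ be the composition of the one-dimensional maximal operators along $e_1,\dots,e_m$. If $u$ is parallel to $e$ and $w\ge0$, then $E_uw\le CM_ew$. Consequently, if all the tuples $u^\mu$ are parallel to $e$ and $h_\mu\ge0$, then
$$
\Big\|\sum_\mu E_{u^\mu}h_\mu\Big\|_r\le C\Big\|\sum_\mu h_\mu\Big\|_r .
$$
\end{Rem}
\begin{proof}
The first claim is standard. The second follows by duality, since $M_e$ is bounded on $L^{r'}$ uniformly in $e$.
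\end{proof}

We call $\F$ a \emph{family of boxes} if the lists of vectors of its cells are all parallel to one linearly independent tuple. The next two lemmas are proved in Section~\ref{SecBox}.

\begin{Le}\label{LeBox}
If $\F$ is a family of boxes, then for every $f\in L^2\cap L^\infty$ we have
$$
\|H_\F\|_r^r\le C(n,r)\,\|f\|_\infty^{2r-2}\|H_\F\|_1 .
$$
\end{Le}

\begin{Le}\label{LeRepl}
Let $\F$ be a family of cells with at most $k$ pairs, and let $e=(e_1,\dots,e_m)$ be linearly independent. Suppose that for each $\Delta\in\F$ a tuple $u=u(\Delta)$ parallel to $e$ is given. Suppose also that some positions $i$ are marked, the same for all cells, and that the vectors of $\Delta$ in these positions have the form $\sum_a\theta_au_a$ with $|\theta_a|\le1$. Then there are families $\F^1,\dots,\F^{6^n}$ such that
$$
\Big\|\sum_{\Delta\in\F}E_{u(\Delta)}|f_\Delta|^2\Big\|_r\le C(n,k,r)\sum_l\|H_{\F^l}\|_r .
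$$
Each cell $\Delta'\in\F^l$ arises from some $\Delta\in\F$ by deleting the marked pairs and appending $m$ pairs whose vectors are parallel to $e$. Moreover, $3\Delta'\subset3\Delta$.
\end{Le}

The following lemma is the main step.

\begin{Le}\label{LeLoc}
Let $\F$ be a family, let $A=A_i(\F)$, and let $v_\Delta$ be the $i$th vector of $\Delta$. Suppose that $A\subset V$ and that $\omega_1,\dots,\omega_m$ is a basis of $V^*$ not vanishing on $A$. Let $e_1,\dots,e_m$ be the dual basis of $V$. Put $u_a(\Delta)=\omega_a(v_\Delta)e_a$ and $\F_{a,b,j}=\{\Delta\in\F\colon v_\Delta\in A_{a,b,j}\}$. Then
$$
\|H_\F\|_r^r\le C\Big\|\sum_{\Delta\in\F}E_{u(\Delta)}|f_\Delta|^2\Big\|_r^r+C\sum_{b<a}\sum_{j\in\Z}\|H_{\F_{a,b,j}}\|_r^r,
$$
where $C=C(n,r)$.
\end{Le}

\begin{proof}
We denote the pairs $(a,b)$ with $b<a$ by $\sigma$, and write
$$
H=H_\F,\qquad H_{\sigma,j}=H_{\F_{a,b,j}},\qquad H^\circ=\sum_\Delta E_{u(\Delta)}|f_\Delta|^2.
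$$
For $\eta\in\R^n$, put $\eta_a=\langle e_a,\eta\rangle$. Take $\kappa\in C_c^\infty(0,\infty)$ equal to $1$ on $[\frac1{2n},4n]$, and let $T_{\sigma,j}$ have multiplier $\kappa(2^{-j}|\eta_b/\eta_a|)$. For a nonempty set $\Gamma$ of pairs and $J=(j_\sigma)\in\Z^\Gamma$, put $T_{\Gamma,J}=\prod_{\sigma\in\Gamma}T_{\sigma,j_\sigma}$.

By the Marcinkiewicz multiplier theorem, the operators $\sum_j\pm T_{\sigma,j}$ are bounded on $L^{r'}$ uniformly in the signs. We multiply them over $\sigma\in\Gamma$, with independent signs, and apply Khintchine's inequality in each $\sigma$. By duality this gives
\begin{equation}\label{Wedges}
\Big\|\sum_JT_{\Gamma,J}h_J\Big\|_r\le C\Big\|\Big(\sum_J|h_J|^2\Big)^{1/2}\Big\|_r .
\end{equation}

Fix $\Delta$, put $t_a=\omega_a(v_\Delta)$, and define $j_\sigma(\Delta)$ by the condition $v_\Delta\in A_{a,b,j_\sigma(\Delta)}$. The spectrum of $|f_\Delta|^2$ lies in the slab
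$$
|\langle v_\Delta,\eta\rangle|=\Big|\sum_at_a\eta_a\Big|\le4,
$$
wherever the cell is situated. Let $P_\Delta$ have multiplier $\prod_a\psi(t_a\eta_a/8)$. On the spectrum of $h_\Delta=(1-P_\Delta)|f_\Delta|^2$, the largest of the numbers $|t_a\eta_a|$ is at least $8$. Hence the second largest is at least $\frac1{2n}$ times the largest. For the corresponding pair $\sigma$, the multiplier of $T_{\sigma,j_\sigma(\Delta)}$ equals $1$ at $\eta$. Therefore
$$
\prod_\sigma\big(1-T_{\sigma,j_\sigma(\Delta)}\big)h_\Delta=0 .
$$
Expanding the product and summing over $\Delta$, we obtain
$$
H=\sum_\Delta P_\Delta|f_\Delta|^2-\sum_{\Gamma\ne\varnothing}(-1)^{|\Gamma|}\sum_{J\in\Z^\Gamma}T_{\Gamma,J}h_{\Gamma,J},
$$
where $h_{\Gamma,J}$ is the sum of those $h_\Delta$ for which $(j_\sigma(\Delta))_{\sigma\in\Gamma}=J$.

By Fact~\ref{FactKernel}, $\sum_\Delta\big|P_\Delta|f_\Delta|^2\big|\le CH^\circ$. If $\sigma\in\Gamma$, the partition of $\F$ according to $J$ refines the partition according to $j_\sigma$. Since the functions $|f_\Delta|^2$ are nonnegative, it follows that
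$$
\Big(\sum_J|h_{\Gamma,J}|^2\Big)^{1/2}\le CH^\circ+\Big(\sum_jH_{\sigma,j}^2\Big)^{1/2}\le CH^\circ+H^{1/2}\big(\sup_jH_{\sigma,j}\big)^{1/2}.
$$
Now~\eqref{Wedges} and the Cauchy--Schwarz inequality imply
$$
\|H\|_r\le C\|H^\circ\|_r+C\|H\|_r^{1/2}\sum_\sigma\big\|\sup_jH_{\sigma,j}\big\|_r^{1/2}.
$$
The norm $\|H\|_r$ is finite, so it can be absorbed into the left-hand side. It remains to note that $\|\sup_jH_{\sigma,j}\|_r^r\le\sum_j\|H_{\sigma,j}\|_r^r$.
\end{proof}

\paragraph{Proof of Theorem~\ref{Diag}.}
First, let all the $\F_\alpha$ be families of boxes. By Lemma~\ref{LeBox} and the Plancherel theorem,
$$
\sum_\alpha\|H_{\F_\alpha}\|_r^r\le C\|f\|_\infty^{2r-2}\|f\|_2^2,\qquad f\in L^2\cap L^\infty.
$$
Consider the sublinear operator $f\mapsto(H_{\F_\alpha}^{1/2})_\alpha$, with values in functions of $(x,\alpha)$. We see that it is of restricted type $(2r,2r)$ for every $r\in(1,\infty)$. By real interpolation it is of strong type in the same range, which is the claim.

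Now we use induction on $L$, for all $k$ at once. Let $L=0$, so that within each family the $i$th vectors are parallel to each other. Among the vectors of a cell $\Delta$, choose a basis $u(\Delta)$ of their span that generates a parallelepiped of maximal volume. By Cramer's rule, all the vectors of $\Delta$ have coordinates of modulus at most $1$ in this basis. If $c_a$ are the numbers paired with $u_a$, the multiplier $\prod_a\psi((\langle u_a,\xi\rangle-c_a)/2)$ leaves $f_\Delta$ unchanged. So Fact~\ref{FactKernel} gives
\begin{equation}\label{Repr}
|f_\Delta|^2\le CE_{u(\Delta)}|f_\Delta|^2 .
\end{equation}
We split each $\F_\alpha$ into at most $2^k$ families according to the positions of the chosen vectors, and apply Lemma~\ref{LeRepl} with all positions marked. Because of the inclusions $3\Delta'\subset3\Delta$, the resulting families of boxes form at most $2^k6^n$ systems. This settles the case $L=0$.

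Let $L\ge1$. We may discard the families of class $(k,L-1)$. For each of the others, choose $i$ such that $A_i(\F_\alpha)$ has positive order. If this order is realized by case~1 of Definition~\ref{DefOrder}, then $\F_\alpha$ splits into two families of class $(k,L-1)$.

If it is realized by case~2, we apply Lemma~\ref{LeLoc}. The families $(\F_\alpha)_{a,b,j}$ are of class $(k,L-1)$. For fixed $(a,b)$, they form a system indexed by $(\alpha,j)$. To the first term in Lemma~\ref{LeLoc} we apply Lemma~\ref{LeRepl} with the position $i$ marked, which is possible because $v_\Delta=\sum_au_a(\Delta)$. The position $i$ is then replaced by at most $n$ positions of order $0$. So the families $\F_\alpha^l$ are of class $(k+n,L-1)$, and for fixed $l$ they form a system.

Thus the induction hypothesis has to be applied to a bounded number of systems, and the theorem follows.

\section{Conclusion of the proof}\label{SecConc}

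\paragraph{Proof of (b)$\Rightarrow$(c).}
Put $r=p/2$. Let $v_1,\dots,v_N$ be nonzero multiples of elements of $\Omega$, and let $g_1,\dots,g_N$ be Schwartz functions with compact spectra. Since $\Omega$ spans $\R^n$, the spectrum of $g_l$ lies in a parallelepiped $Q_l$ with normals in $\Omega$, one of which is parallel to $v_l$. Choose $\xi_l$ so that the sets $Q_l+\xi_l$ are disjoint. By Khintchine's inequality, for some choice of signs the function $f=\sum_l\pm e^{2\pi i\langle\xi_l,x\rangle}g_l$ satisfies
$$
\|f\|_p^2\le C\Big\|\sum_l|g_l|^2\Big\|_r.
$$

Let $\Pi_{l,t}$ be the Fourier projection onto the slab $t<\langle v_l,\xi\rangle<t+1$. We cut $Q_l$ by the hyperplanes $\langle v_l,\xi\rangle\in t+\Z$, shift the slices by $\xi_l$, and apply~(b):
\begin{equation}\label{Slices}
\Big\|\sum_l\sum_{z\in\Z}|\Pi_{l,t+z}g_l|^2\Big\|_r\le C\Big\|\sum_l|g_l|^2\Big\|_r .
\end{equation}
Next,
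$$
\Pi_{l,t}g(x)=\int_\R g(x-\tau v_l)\,e^{2\pi i(t+1/2)\tau}\,\frac{\sin\pi\tau}{\pi\tau}\,d\tau .
$$
So the Plancherel theorem gives
$$
\int_\R|\Pi_{l,t}g(x)|^2\,dt=\int_\R|g(x-\tau v_l)|^2\Big(\frac{\sin\pi\tau}{\pi\tau}\Big)^2d\tau\ge c\,R_l|g|^2(x),
$$
where $R_lh(x)=\int_{-1/2}^{1/2}h(x-\tau v_l)\,d\tau$. Integrating~\eqref{Slices} over $t\in[0,1]$, we obtain
$$
\Big\|\sum_lR_lh_l\Big\|_r\le C\Big\|\sum_lh_l\Big\|_r
$$
for $h_l=|g_l|^2$, and by density for all nonnegative $h_l\in L^r$. By duality, $\|\max_lR_lw\|_{r'}\le C\|w\|_{r'}$ for $w\ge0$. The constant does not depend on $N$ or on the vectors $v_l$, so~(c) holds with $q=r'$.

\paragraph{Proof of (c)$\Rightarrow$(d).}
Suppose that $\rk_\varepsilon(A,\omega)\ge s$ for some $A\subset\Omega$ and some $\omega$, where $\varepsilon=4^{-s}$. We show that this is impossible if $s$ is large.

Normalize the vectors of $A$ by $\omega(v)=1$. There is a binary tree of depth $s$ with a vector $v\in A$ at each leaf and a functional $\ell_\nu$ at each inner vertex $\nu$. Its edges are denoted by $(\nu,i)$, $i=0,1$, and $|\ell_\nu(v)-i|\le\varepsilon$ whenever $(\nu,i)$ lies on the path to $v$.

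Let $\alpha_\nu$ be independent random variables, uniformly distributed on $\R/8\Z$. Let $U_v$ be the set of all $z\in\R^n$ such that
$$
\ell_\nu\big(z-\omega(z)v\big)+\alpha_\nu\in[4i,4i+4)\pmod 8
$$
for every edge $(\nu,i)$ on the path to $v$. This set is a union of lines parallel to $v$. Put $U=\bigcup_vU_v$.

Fix $z$ with $x=\omega(z)\in[0,2]$. The variables $\beta_\nu=\ell_\nu(z)+\alpha_\nu$ are independent and uniform. We call the edge $(\nu,i)$ \emph{open} if $\beta_\nu-ix\in[4i,4i+4)$ modulo $8$. The probability that $\beta_\nu-ix$ is within $2\varepsilon$ of $4\Z$ for at least one edge does not exceed $2^{s+1}\varepsilon=2^{1-s}$. Outside this event, $z\in U$ if and only if an open path joins the root to a leaf.

Both edges at $\nu$ are open when $\beta_\nu\in[0,x)$, none is open when $\beta_\nu\in[4,4+x)$, and exactly one is open otherwise. So the probability $P_l$ of an open path in a tree of depth $l$ satisfies
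$$
P_0=1,\qquad P_{l+1}=\Big(1-\frac x4\Big)P_l+\frac x8(2P_l-P_l^2)=P_l-\frac x8P_l^2 .
$$
It follows that $x/8\le1/P_{l+1}-1/P_l\le x$. Therefore
\begin{equation}\label{Perc}
\frac1{1+sx}-2^{1-s}\le\mathbb P(z\in U)\le\frac8{8+sx}+2^{1-s}.
\end{equation}

Choose linear coordinates $z=(y,x)$ with $x=\omega(z)$, and let $D\subset\R^{n-1}$ be a large ball centered at the origin. Put
$$
X=U\cap(2D\times[1,2]),\qquad Y=U\cap(D\times[0,1]).
$$
If $D$ is large enough and $z\in Y\cap U_v$, then $z+\tau v\in X$ for $1-x\le\tau\le2-x$. Hence $M_A\chi_X\ge1/4$ on $Y$, and~(c) gives $|Y|\le C|X|$. Taking expectations and using~\eqref{Perc}, we obtain
$$
\frac{\log(1+s)}s-2^{1-s}\le2^{n-1}C\Big(\frac8s+2^{1-s}\Big).
$$
The constant $C$ does not depend on $A$, $\omega$, or $s$. So this is false for large $s$, and~(d) follows.

\paragraph{Proof of (d)$\Rightarrow$(e).}
Fix $\varepsilon$ and $s$ such that $\rk_\varepsilon(A,\omega)\le s$ for all $A\subset\Omega$ and all $\omega$. We prove by induction on $m$ that the finite subsets of $\Omega$ lying in $m$-dimensional subspaces $V$ have uniformly bounded orders. The case $m=1$ is trivial, so let $m\ge2$.

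We call a function \emph{almost constant} if all its values lie between $t$ and $(1+\varepsilon/2)t$ for some $t\ne0$. Let $1\le d\le m$ and $s_1,\dots,s_d\in\{0,\dots,s\}$. We say that $A\subset\Omega\cap V$ has \emph{type} $(s_1,\dots,s_d)$ if there are $\omega_1,\dots,\omega_d\in V^*$, not vanishing on $A$, with the following properties:
\begin{enumerate}
\item[(i)] $\rk_\varepsilon(A,\omega_b)\le s_b$ for all $b\le d$;
\item[(ii)] if $b<a\le d$ and $\omega_a/\omega_b$ is almost constant on $B\subset A$, then $\rk_\varepsilon(B,\omega_b)<s_b$.
\end{enumerate}
The functionals are not required to be independent. Both properties pass to subsets, and every $A$ has type $(s)$.

\begin{Le}\label{LeBU}
If $A$ has type $(s_1,\dots,s_d)$ and $d<m$, then there is a hyperplane $V'\subset V$ such that $A\setminus V'$ has type $(s_1,\dots,s_d,s)$.
\end{Le}
\begin{proof}
Fix $b\le d$, and call a set $B\subset A$ \emph{heavy} if $\rk_\varepsilon(B,\omega_b)=s_b$. For $\ell\in V^*$, let $\mu_B(\ell)$ and $\delta_B(\ell)$ be the midpoint and the length of the smallest interval containing the values of $\ell/\omega_b$ on $B$. Any two heavy sets satisfy
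$$
|\mu_B-\mu_{B'}|\le(\delta_B+\delta_{B'})/\varepsilon .
$$
Indeed, otherwise they would be separated by $(\ell-\mu_B\omega_b)/(\mu_{B'}-\mu_B)$, contrary to~(i).

Thus the intervals $[\mu_B-\delta_B/\varepsilon,\ \mu_B+\delta_B/\varepsilon]$ with heavy $B$ intersect pairwise, and so they have a common part. Let $\phi_b(\ell)$ be its midpoint. If there are no heavy sets, put $\phi_b=0$. Since $A$ is finite, $\phi_b$ is continuous, and clearly $\phi_b(-\ell)=-\phi_b(\ell)$.

The unit sphere of $V^*$ has dimension $m-1\ge d$. By the Borsuk--Ulam theorem, there is a nonzero $\omega_{d+1}\in V^*$ with $\phi_b(\omega_{d+1})=0$ for all $b\le d$. For this functional, $|\mu_B|\le\delta_B/\varepsilon$ for every $b$ and every heavy $B$. On the other hand, if $\omega_{d+1}/\omega_b$ is almost constant on $B$, then $|\mu_B|\ge|t|$ and $\delta_B\le\varepsilon|t|/2$. So such a set is not heavy, which is~(ii) for $a=d+1$. It remains to put $V'=\ker\omega_{d+1}$.
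\end{proof}

The part of $A$ removed in Lemma~\ref{LeBU} has bounded order by the induction hypothesis. So it suffices to bound the orders of sets of type $(s_1,\dots,s_m)$. There are finitely many such tuples, and we use a second induction with respect to their lexicographic order.

Let $A$ have type $(s_1,\dots,s_m)$. Since $A$ is finite, a small perturbation of $\omega_1,\dots,\omega_m$ gives a basis $\omega'_1,\dots,\omega'_m$ of $V^*$ with $1/2\le\omega_a'/\omega_a\le2$ on $A$. Consider a piece $A_{a,b,j}$ for this basis. On it we have $2^{j-2}\le|\omega_a/\omega_b|\le2^{j+3}$. So it is a union of at most $C/\varepsilon$ sets $B$ on which $\omega_a/\omega_b$ is almost constant.

By~(ii), each such $B$ is empty or has type $(s_1,\dots,s_{b-1},s_b-1)$. By Lemma~\ref{LeBU}, after the removal of at most $m$ hyperplanes it has type
$$
(s_1,\dots,s_{b-1},s_b-1,s,\dots,s).
$$
This tuple precedes $(s_1,\dots,s_m)$. Hence all the pieces $A_{a,b,j}$ have bounded order, and so does $A$. This proves~(e).

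\section{Estimates for boxes}\label{SecBox}
It remains to verify Lemmas~\ref{LeBox} and~\ref{LeRepl}.

\paragraph{Proof of Lemma~\ref{LeBox}.}
The inequality is invariant under linear changes of variables. Freezing the variables on which the multipliers do not act, we may assume that we are in $\R^m$ and that the sets $2\Delta$ are disjoint boxes parallel to the axes. Let $u(\Delta)$ be the list of vectors of $\Delta$, and let $e$ be the standard basis.

Consider the subspace of $L^1(l^2)$ formed by the sequences $(h_\Delta)$ with $\supp\widehat h_\Delta\subset2\Delta$. By Lemma~\ref{LeOs}, the functional $(h_\Delta)\mapsto\int\bar f\sum h_\Delta$ has norm at most $C\|f\|_\infty$ on it. The Hahn--Banach theorem provides functions $g^\Delta$ such that
$$
\sum_\Delta|g^\Delta|^2\le C\|f\|_\infty^2\qquad\text{and}\qquad f_\Delta=(g^\Delta)_\Delta .
$$
To get the second relation, we test the functional on translates of the kernel of the operator $f\mapsto f_\Delta$.

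Let $w\ge0$ and $\|w\|_{r'}=1$, and put $w_\Delta=E_{u(\Delta)}w$. By~\eqref{Repr} and H\"older's inequality,
\begin{equation}\label{Hold}
\int H_\F\,w\le C\sum_\Delta\int|f_\Delta|^2w_\Delta\le C\|H_\F\|_1^{1/r}\Big(\sum_\Delta\int|f_\Delta|^2w_\Delta^{r'}\Big)^{1/r'} .
\end{equation}
Since $\rho(\tau+\tau')\le C\rho(\tau')/\rho(\tau)$, we have
$$
w_\Delta(x+\tau\cdot u(\Delta))\le Cw_\Delta(x)/\rho(\tau).
$$
Applying Fact~\ref{FactKernel} with $N=r'+1$ to $(g^\Delta)_\Delta$, and then Fact~\ref{FactMax}, we obtain
$$
\int|f_\Delta|^2w_\Delta^{r'}\le C\int|g^\Delta|^2w_\Delta^{r'}\le C\int|g^\Delta|^2(M_ew)^{r'} .
$$
The sum over $\Delta$ is at most $C\|f\|_\infty^2$. So~\eqref{Hold} gives $\|H_\F\|_r\le C\|H_\F\|_1^{1/r}\|f\|_\infty^{2/r'}$, as required.

\paragraph{Proof of Lemma~\ref{LeRepl}.}
Take $\varphi\in C_c^\infty(-1,1)$ with $\sum_{z\in\Z}\varphi(t-z)\equiv1$. Fix $\Delta\in\F$, and write $u=u(\Delta)$. We have $f_\Delta=\sum_{z\in\Z^m}g_z$, where
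$$
\widehat g_z(\xi)=\widehat{f_\Delta}(\xi)\prod_a\varphi\big(10n\langle u_a,\xi\rangle-z_a\big).
$$
We keep only the indices with $g_z\ne0$. There are finitely many of them, because $f$ has compact spectrum. Let $\Delta_z$ be obtained from $\Delta$ by deleting the marked pairs and appending the pairs $(10n\,u_a,z_a)$, $a=1,\dots,m$.

Let $\xi\in3\Delta_z$ and $\xi_0\in\supp\widehat g_z$. Then $|\langle u_a,\xi-\xi_0\rangle|<\frac4{10n}$ for all $a$, and so $|\langle v,\xi-\xi_0\rangle|<1$ for every marked vector $v$. Since $\xi_0\in2\Delta$, this shows that $3\Delta_z\subset3\Delta$. Also, the sets $3\Delta_z$ are disjoint when $z$ runs over one residue class modulo $6$. We let $\F^l$ consist of the cells $\Delta_z$ with $\Delta\in\F$ and $z$ in the $l$th class, and we leave $\F^l$ empty for $l>6^m$.

Since $\varphi\psi=\varphi$, the function $g_z$ is obtained from $f_{\Delta_z}$ by the multiplier
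$$
\prod_a\varphi\big(10n\langle u_a,\xi\rangle-z_a\big)\prod_{i\text{ marked}}\psi(\langle v_i,\xi\rangle-c_i).
$$
As a function of the variables $\langle u_a,\xi\rangle$, it is supported in a unit cube, and its derivatives are bounded in terms of $n$ and $k$. By Fact~\ref{FactKernel},
\begin{equation}\label{gz}
|g_z|^2\le CE_u|f_{\Delta_z}|^2 .
\end{equation}

Fix a nonzero Schwartz function $\zeta$ on $\R^m$ with compact spectrum. For fixed $x$ and $\tau_0$, the spectra of the functions $\tau\mapsto g_z(x-\tau\cdot u)\zeta(\tau-\tau_0)$ have bounded overlap. By the Plancherel theorem,
$$
\int|f_\Delta(x-\tau\cdot u)|^2|\zeta(\tau-\tau_0)|^2d\tau\le C\sum_z\int|g_z(x-\tau\cdot u)|^2|\zeta(\tau-\tau_0)|^2d\tau .
$$
We integrate this against $\rho(\tau_0)\,d\tau_0$ and note that $\rho*|\zeta|^2\asymp\rho$. Together with~\eqref{gz}, this gives
$$
E_u|f_\Delta|^2\le C\sum_zE_u|g_z|^2\le C\sum_zE_u|f_{\Delta_z}|^2 .
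$$
Summation over $\Delta$ and Fact~\ref{FactMax} complete the proof.

\begin{thebibliography}{99}
\small
\bibitem{ADHPR} N.~Accomazzo, F.~Di Plinio, P.~Hagelstein, I.~Parissis, L.~Roncal, \emph{Directional square functions}, Anal. PDE \textbf{16} (2023).
\bibitem{Ba} M.~Bateman, \emph{Kakeya sets and directional maximal operators in the plane}, Duke Math. J. \textbf{147} (2009), 55--77.
\bibitem{BaKa} M.~Bateman, N.~H.~Katz, \emph{Kakeya sets in Cantor directions}, Math. Res. Lett. \textbf{15} (2008), 73--81.
\bibitem{Bo} J.~Bourgain, \emph{On square functions on the trigonometric system}, Bull. Soc. Math. Belg. S\'er. B \textbf{37} (1985), 20--26.
\bibitem{Ca} A.~Carbery, \emph{Differentiation in lacunary directions and an extension of the Marcinkiewicz multiplier theorem}, Ann. Inst. Fourier \textbf{38} (1988), 157--168.
\bibitem{Co} A.~C\'ordoba, \emph{Geometric Fourier analysis}, Ann. Inst. Fourier \textbf{32} (1982), 215--226.
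\bibitem{CoFe} A.~C\'ordoba, R.~Fefferman, \emph{On the equivalence between the boundedness of certain classes of maximal and multiplier operators in Fourier analysis}, Proc. Nat. Acad. Sci. USA \textbf{74} (1977), 423--425.
\bibitem{Fe} C.~Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. \textbf{94} (1971), 330--336.
\bibitem{Jo} J.-L.~Journ\'e, \emph{Calder\'on--Zygmund operators on product spaces}, Rev. Mat. Iberoamericana \textbf{1} (1985), no.~3, 55--91.
\bibitem{KiPa} S.~V.~Kislyakov, D.~V.~Parilov, \emph{On the Littlewood--Paley theorem for arbitrary intervals}, Zap. Nauchn. Sem. POMI \textbf{327} (2005), 98--114.
\bibitem{KrPr} E.~Kroc, M.~Pramanik, \emph{Lacunarity, Kakeya-type sets and directional maximal operators}, preprint, 2014.
\bibitem{Kr} S.~Kr\'ol, \emph{A counterexample to the weighted endpoint estimate for the Rubio de Francia square function}, arXiv:2612.02871.
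\bibitem{Ku} D.~S.~Kurtz, \emph{Littlewood--Paley and multiplier theorems on weighted $L^p$ spaces}, Trans. Amer. Math. Soc. \textbf{259} (1980), 235--254.
\bibitem{NSW} A.~Nagel, E.~M.~Stein, S.~Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. USA \textbf{75} (1978), 1060--1062.
\bibitem{Os1} N.~N.~Osipov, \emph{One-sided Littlewood--Paley inequality in $\R^n$ for $0<p\le2$}, Zap. Nauchn. Sem. POMI \textbf{376} (2010), 88--115.
\bibitem{Os2} N.~N.~Osipov, \emph{Littlewood--Paley--Rubio de Francia inequality in Morrey--Campanato spaces}, arXiv:1211.0696.
\bibitem{PR1} J.~Parcet, K.~M.~Rogers, \emph{Differentiation of integrals in higher dimensions}, Proc. Nat. Acad. Sci. USA \textbf{110} (2013), 4941--4944.
\bibitem{PR2} J.~Parcet, K.~M.~Rogers, \emph{Directional maximal operators and lacunarity in higher dimensions}, Amer. J. Math. \textbf{137} (2015), 1535--1557.
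\bibitem{Ru} J.~L.~Rubio de Francia, \emph{A Littlewood--Paley inequality for arbitrary intervals}, Rev. Mat. Iberoamericana \textbf{1} (1985), no.~2, 1--14.
\bibitem{ShSh} V.~Shakhmurov, R.~Shahmurov, \emph{A counterexample to Rubio de Francia's weighted Littlewood--Paley conjecture}, arXiv:2611.36754.
\bibitem{SjSj} P.~Sj\"ogren, P.~Sj\"olin, \emph{Littlewood--Paley decompositions and Fourier multipliers with singularities on certain sets}, Ann. Inst. Fourier \textbf{31} (1981), 157--175.
\end{thebibliography}

\end{document}
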